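\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\al{\alpha}
\def\de{\delta}
\def\si{\sigma}
\def\ka{\kappa}
\def\ti{\tilde}
\def\R{\mathbb R}
\def\Sc{{\rm R}}
\def\bSc{\bar{\rm R}}
\def\E{\mathcal E}
\def\Lie{\mathcal L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ricci}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Bi-Lipschitz smoothing in dimension three]{Bi-Lipschitz smoothing of
non-collapsed Ricci limit spaces in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-collapsed three dimensional Ricci flow with Ricci
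curvature bounded from below is uniformly bi-Lipschitz to its initial metric
for a short time, after a change of gauge. As a consequence, non-collapsed
three dimensional Ricci limit spaces have bi-Lipschitz charts at every point,
singular or not.
\end{abstract}

\maketitle

\section{Introduction}
All manifolds considered here are smooth, connected and without boundary.
A Ricci flow $(M,g(t))_{t\in[0,T]}$ is a solution of
$\partial_t g=-2\Ricci(g)$ which is smooth up to time zero. Completeness is
assumed only where we say so. A map is \emph{$L$-bi-Lipschitz} if it changes
each distance by a factor between $1/L$ and $L$.

J.~Cheeger and T.~Colding \cite{CC} proved that a non-collapsed limit of
manifolds with Ricci curvature bounded from below has bi-H\"older charts near
its \emph{regular} points, that is, the points whose tangent cones are
euclidean. In dimension three, M.~Simon and P.~Topping \cite{ST1,ST2},
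continuing \cite{Si1,Si2} and using ideas of R.~Hochard, obtained bi-H\"older
charts at \emph{all} points. See \cite{BPS} for another approach to the
topology of these spaces. It has long been asked whether bi-H\"older can be
replaced by bi-Lipschitz in results of this kind: see Open Problem 2.2 of
\cite{Na}. Near regular points this was recently answered in the preprint
\cite{OA}, for non-collapsed RCD spaces of any dimension. We answer the
question in dimension three, with no exceptional set.

\begin{theorem}\label{local}
For every $v_0>0$ there are $L=L(v_0)$ and $\de_0=\de_0(v_0)>0$ with the
following property. Let $(M^3,g)$ be a Riemannian manifold and
$B_r(x_0)\Subset M$ a ball such that
\begin{itemize}
\item $\vol(B_r(x_0))\geq v_0r^3$ and
\item $\Ricci\geq-\frac1{r^2}$ on $B_r(x_0)$.
\end{itemize}
Then there is a smooth embedding $\Psi:B_{\de_0r}(x_0)\to\R^3$ with
$\Psi(x_0)=0$ such that
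\begin{itemize}
\item $\frac1Ld(x,y)\leq|\Psi(x)-\Psi(y)|\leq L\,d(x,y)$ for all
$x,y\in B_{\de_0r}(x_0)$,
\item the image of $\Psi$ contains the ball of radius $\de_0r/L$ about $0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{limit}
Let $X$ be a pointed Gromov--Hausdorff limit of complete manifolds
$(M_i^3,g_i,y_i)$ with $\Ricci(g_i)\geq-1$ and $\vol(B_1(y_i))\geq v_0>0$.
Then every point of $X$ has an open neighbourhood which is bi-Lipschitz
homeomorphic to an open subset of $\R^3$.
\end{theorem}

\begin{remark}
The constant $v_0$ may be arbitrarily small, so the balls need not be close
to euclidean ones. Sharp edges and vertices are allowed, and so are points
with more than one tangent cone. The result of \cite{OA}, which concerns
regular points, is not used. For bi-Lipschitz charts on surfaces see
\cite{BL}.
\end{remark}

\begin{remark}
Both theorems are false in dimension four: the Eguchi--Hanson metric blows
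down to $\R^4/\{\pm1\}$, which is not a manifold. Also, charts made of
harmonic functions or of distance functions can fail to be bi-Lipschitz even
at regular points of a limit space: see \cite{CN} and Example 2.3 of
\cite{Na}.
\end{remark}

There are global versions. Let $\mathcal M(v_0,D)$ be the Gromov--Hausdorff
closure of the set of closed three-manifolds with $\Ricci\geq-1$, diameter at
most $D$, and $\vol(B_1(x))\geq v_0$ for all $x$.

\begin{theorem}\label{global}
For every $v_0>0$ there is an $L=L(v_0)$ such that the following hold.
\begin{itemize}
\item[(i)] A complete $(M^3,g)$ with $\Ricci\geq0$ and
$\vol(B_r(x_0))\geq v_0r^3$ for all $r>0$ is $L$-bi-Lipschitz homeomorphic to
$\R^3$.
\item[(ii)] Every $X\in\mathcal M(v_0,D)$ is $L$-bi-Lipschitz homeomorphic to
a smooth closed Riemannian manifold.
\item[(iii)] For $\eta>0$ there is a $\de=\de(v_0,D,\eta)>0$ such that, if
$X,X'\in\mathcal M(v_0,D)$ and $d_{GH}(X,X')<\de$, then there is an
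$L$-bi-Lipschitz homeomorphism $f:X\to X'$ with
$|d(f(x),f(y))-d(x,y)|\leq\eta$ for all $x,y\in X$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (iii) is a Ricci curvature counterpart, in dimension three, of the
Lipschitz stability theorem which G.~Perelman announced for Alexandrov spaces
(see \cite{Ka}).
\end{remark}

These results follow from a local theorem about Ricci flow. As in \cite{Si2},
the curvature is bounded by $c_0/t$ and nothing is required of the solution
far from the region considered. We write $d_t$ and ${}^tB_r(x)$ for the
distance and the balls of $g(t)$.

\begin{theorem}\label{flow}
For every $c_0\geq1$ there are $L=L(c_0)$ and $T_0=T_0(c_0)>0$ with the
following property. Let $(M^3,g(t))_{t\in[0,T]}$, $0<T\leq T_0$, be a Ricci
flow and $\Omega\Subset M$ an open set such that
\begin{itemize}
\item ${}^0B_1(x)\Subset M$ and $\vol({}^0B_1(x))\geq\frac1{c_0}$ for all
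$x\in\Omega$,
\item $\Ricci(g(t))\geq-c_0$ and $|\Riem(g(t))|\leq\frac{c_0}t$ on $M$ for all
$t\in(0,T]$.
\end{itemize}
Then there is a smooth embedding $\Phi:\Omega\to M$ such that
\begin{itemize}
\item $L^{-2}g(0)\leq\Phi^*g(T)\leq L^2g(0)$ on $\Omega$,
\item $d_T(x,\Phi(x))\leq\sqrt T$ for all $x\in\Omega$.
\end{itemize}
\end{theorem}

\begin{remark}
One cannot take $\Phi$ to be the identity. Solitons coming out of cones show
that the identity satisfies only H\"older estimates (see Section 3 of
\cite{ST2}). Our $\Phi$ is the flow of a vector field. Near a point $p$ and at
scale $\sqrt t$, the solution differs from an expanding soliton centred at $p$
by an error which is square integrable with respect to $dt/t$. We construct a
vector field $Y$ for which $t|\Lie_Yg-2\Ricci|$ is bounded by the
\emph{square} of this error. That square summable errors can lead to
bi-Lipschitz maps is familiar from Reifenberg theory \cite{DT}.
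\end{remark}

\begin{remark}
The estimates are based on the method of \cite{Si2}, which has two parts.
First, the bound $c_0/t$ allows one to localise with functions of
$d_t+m_0\sqrt t$, a device which goes back to \cite{Pe} and \cite{Ch}.
Second, a reaction term of size $1/t$ is absorbed by comparison with a bounded
quantity of the type $1+t\Sc$. There the method bounds the curvature operator
from below. Here it bounds the soliton error, and the Ricci curvature in the
directions of almost splitting, from above. Other borrowed ideas are credited
where they occur.
\end{remark}

\section{A cut-off function adapted to a given scale}\label{seccut}

\noindent{\bf Notation}
\begin{itemize}
\item[] $\Omega_s:=\{x\in M\ |\ d_0(x,\Omega)<s\}$.
\item[] $\Sc$ is the scalar curvature and $\bSc:=\Sc+4$. In an orthonormal
frame, $R_{ijij}$ is a sectional curvature, and
$(\mathring Rh)_{ij}:=R_{ipjq}h_{pq}$.
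\item[] $\Box:=\partial_t-\Delta$ on functions, and $\Box:=D_t-\Delta$ on
tensors, where $D_t$ is the time derivative in Uhlenbeck's evolving
orthonormal frames. Thus $D_tg=0$.
\item[] Integrals at time $t$ are taken with respect to the volume form of
$g(t)$.
\item[] $\zeta:\R\to[0,1]$ is a fixed smooth non-increasing function, equal to
$1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item[] $C$ denotes constants which depend only on $c_0$, and $C_m$ constants
which depend only on $c_0$ and $m$.
\end{itemize}

In Sections \ref{seccut}--\ref{secflow}, the flow is the one from Theorem
\ref{flow}. We decrease $T_0=T_0(c_0)\leq\frac18$ finitely many times without
comment. After a parabolic rescaling by a large factor depending only on
$c_0$, we have $\Ricci\geq-1$ everywhere, and for $x\in\Omega_{20}$ and
$t\in(0,T]$:
\begin{itemize}
\item[(a)] ${}^0B_{100}(x)\Subset M$, ${}^0B_{100}(x)\neq M$, and
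$r^3/C\leq\vol({}^0B_r(x))\leq Cr^3$ for $r\leq100$;
\item[(b)] $d_0(x,y)-C\sqrt t\leq d_t(x,y)\leq2d_0(x,y)$ whenever one of the
two distances is at most $10$;
\item[(c)] $|\nabla^m\Riem|(x,t)\leq C_mt^{-1-m/2}$ and
$\inj_{g(t)}(x)\geq\sqrt t/C$.
\end{itemize}
Here (a) follows from Bishop--Gromov comparison and (b) from Lemmas 2.2 and
3.1 of \cite{ST2}. Statement (c) consists of Shi's local estimates \cite{Sh}
and Lemma 4.1 of \cite{ST2}.

The eigenvalues of $\Ricci$ lie in $[-1,\Sc+2]$, and the volume of a fixed set
has time derivative $-\int\Sc$. Hence, for $x\in\Omega_{20}$,
\begin{equation}\label{scal}
\bSc\geq1,\qquad|\Riem|\leq C\bSc,\qquad
\int_0^T\!\!\int_{{}^0B_3(x)}\bSc\leq C.
\end{equation}

By (c), the geometry of
$\mathcal P(x,t):={}^tB_{\sqrt t}(x)\times[\frac t2,t]$, $x\in\Omega_{10}$, is
bounded at scale $\sqrt t$. Let $h$ solve $\Box h=\mathcal Ah+F$ there, where
$\mathcal A$ is one of $\Sc$, $\bSc$, $2\mathring R$. Interior estimates for
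linear parabolic systems give
\begin{equation}\label{interior}
t^{\frac m2}|\nabla^mh|(x,t)\leq C_m\Big(t^{-\frac32}\sup_{[t/2,t]}
\int_{{}^tB_{\sqrt t}(x)}|h|
+\sum_{i\leq m+1}t^{1+\frac i2}\sup_{\mathcal P(x,t)}|\nabla^iF|\Big).
\end{equation}

We shall use a smooth, locally finite partition of unity $\{\chi_\al\}$ on
$\Omega_{15}\times(0,T]$, of multiplicity at most $C$, together with points
$x_\al$ and radii $r_\al$, such that on the support of $\chi_\al$
\begin{equation}\label{partition}
\begin{gathered}
\tfrac12r_\al\leq\sqrt t\leq2r_\al,\qquad d_0(x,x_\al)\leq Cr_\al,\\
|\nabla^m\chi_\al|\leq C_mt^{-m/2},\qquad|\partial_t\chi_\al|\leq C/t.
\end{gathered}
\end{equation}
To construct it, fix $\lambda=\lambda(c_0)\in(0,1)$ such that
$4\lambda\sqrt t$ is less than the injectivity radius bound in (c). For each
$r=2^{-j}\sqrt T$, $j\geq0$, take a maximal $\lambda r$-separated subset
$\{x_\al\}$ of $(\Omega_{15},d_{r^2})$, and put $r_\al=r$. Multiply
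$\zeta(d_{r^2}(x_\al,\cdot)/(\lambda r))$ by a fixed bump function of $t/r^2$
which is $1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$. Then divide
each of these products by the sum of all of them, which is at least $1$. The
stated bounds follow from (b) and (c).

We need a cut-off function for both the heat operator and its adjoint. For
this reason we smooth the distance function before adding the term
$m_0\sqrt t$ used in \cite{Si2}.

\begin{lemma}\label{dist}
For $p\in\Omega_{10}$ there is a continuous function $\ti d_p$ on
$\Omega_{15}\times[0,T]$, smooth for $t>0$, such that
\begin{itemize}
\item[(i)] $d_0(p,\cdot)+\sqrt t\leq\ti d_p\leq d_0(p,\cdot)+C\sqrt t$,
\item[(ii)] $|\nabla\ti d_p|\leq C$ and
$\partial_t\ti d_p\geq|\Delta\ti d_p|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f=\sum_\al d_0(p,x_\al)\chi_\al$. When differentiating $f$ at $(x,t)$ we
may subtract the number $d_0(p,x)$ from all the coefficients, and the relevant
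ones are then bounded by $C\sqrt t$. So $|f-d_0(p,\cdot)|\leq C\sqrt t$,
$|\nabla f|\leq C$ and $|\partial_tf|+|\Delta f|\leq C/\sqrt t$. Take
$\ti d_p=f+m_0\sqrt t$ with $m_0=m_0(c_0)$ large.
\end{proof}

For $0<r\leq1$ put
\[
W_r(s):=\frac{r^4}{(r+s)^7},\qquad
\omega_{p,r}:=W_r(\ti d_p)\,\zeta^2(\ti d_p).
\]
The function $\omega=\omega_{p,r}$ vanishes outside ${}^0B_2(p)$. Since
$W_r\zeta^2$ is non-increasing, Lemma \ref{dist} gives
\begin{equation}\label{omega}
\begin{aligned}
(\partial_t+\Delta)\omega&\leq C|(W_r\zeta^2)''|(\ti d_p)
\leq C(r^{-2}\omega+r^4),\\
|\nabla\omega|^2&\leq C\omega\,(r^{-2}\omega+r^4).
\end{aligned}
\end{equation}
At time zero, with $d=d_0(p,\cdot)$, (a) implies
\begin{equation}\label{moments}
\int_{{}^0B_3(p)}W_r(d)\leq C,\qquad\int_{{}^0B_3(p)}d^2\,W_r(d)\leq Cr^2.
\end{equation}

It was observed in \cite{BCW} that the operator $\Box-\Sc$ is well suited to
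integral estimates, because the volume form evolves by $-\Sc$. See \cite{La}
for a localisation. We use the following version.

\begin{proposition}\label{L1}
Let $p\in\Omega_{10}$, $r^2\leq T$ and $\omega=\omega_{p,r}$. Suppose that
$Q\geq0$ is a bounded smooth function on ${}^0B_2(p)\times[0,r^2]$ with
\[
(\Box-\bSc)Q+F_1\leq F_2+\Div Z,
\]
where $F_1,F_2\geq0$ are continuous and $Z$ is a smooth vector field. Then
\[
\sup_{[0,r^2]}\int Q\omega+\iint F_1\omega\leq
C\int Q\omega\,\Big|_{t=0}+C\iint\big(F_2\omega+|Z||\nabla\omega|+r^4Q\big),
\]
the double integrals being taken over ${}^0B_2(p)\times[0,r^2]$.
\end{proposition}
\begin{proof}
For $t>0$, integration by parts and \eqref{omega} give
\begin{align*}
\frac d{dt}\int Q\omega&=\int\omega(\Box-\Sc)Q+Q(\partial_t+\Delta)\omega\\
&\leq\frac C{r^2}\int Q\omega
+\int\big((F_2-F_1)\omega+|Z||\nabla\omega|+Cr^4Q\big).
\end{align*}
Apply Gronwall's lemma on $[0,r^2]$.
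\end{proof}

\section{A replacement for the squared distance at time zero}

Everything in this section refers to $g(0)$. On a cone with vertex $p$, the
function $u=\frac12d^2(p,\cdot)$ satisfies $\nabla^2u=g$ and
$\Ricci(\nabla u,\nabla u)=0$. We construct one function for which the errors
in these equations are summable over all scales. The identity \eqref{colding}
on which this rests is due to T.~Colding \cite{Co}.

\begin{proposition}\label{static}
Let $p\in\Omega_2$ and $d=d_0(p,\cdot)$. There is a smooth function $u$ on
$B_7(p)$ with $|u|\leq Cd^2$ and $|\nabla u|\leq Cd$ such that
\[
\int_{B_7(p)}d^{-3}\,\Theta_p\leq C,\qquad\text{where}\quad
\Theta_p:=|\nabla^2u-g|^2+|\Ricci(\nabla u,\nabla u)|.
\]
\end{proposition}

\begin{proof}
By (a) and $\Ricci\geq-1$, the Poincar\'e inequality on the balls $B_s(p)$,
$s\leq7$, and the Sobolev inequality $\|f\|_6\leq C\|\nabla f\|_2$ for $f$
supported in $B_{11}(p)$, hold with uniform constants \cite{SC}. Let $G$ be
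the Dirichlet Green's function, with pole $p$, of a smooth domain lying
between $B_{10}(p)$ and $B_{11}(p)$. Put $b=1/G$.

\smallskip\noindent{\bf Claim (i).} $d/C\leq b\leq Cd$ and $|\nabla b|\leq C$
on $B_8(p)\setminus\{p\}$.

Laplacian comparison gives $4\pi G\geq\coth d-\coth10$, and so $b\leq Cd$.
The Cheng--Yau estimate \cite{CY} gives $|\nabla\log G|\leq C/d$ on $B_9(p)$.
Since $\int|\nabla\min(G,\lambda)|^2=\lambda$, the Sobolev inequality shows
that $\vol\{G\geq\lambda\}\leq C\lambda^{-3}$. For $x\in B_8(p)$ we have
$G\geq G(x)/C$ on $B_{d(x)/10}(x)$, so (a) implies $G(x)\leq C/d(x)$. The
claim follows.

\smallskip
Put $f=\frac12b^2$, $a=|\nabla b|^2$ and $H=\nabla^2f-ag$.

\smallskip\noindent{\bf Claim (ii).}
$\int_{B_7(p)}d^{-3}\big(|H|^2+|\Ricci(\nabla f,\nabla f)|\big)\leq C$.

Away from $p$ we have $\Delta f=3a$, so $H$ is trace free. Differentiating
$|\nabla f|^2=2fa$ gives $f\nabla a=H(\nabla f)$, and thus
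$|\nabla a|\leq C|H|/d$. Bochner's formula for $f$ reads
\[
f\Delta a-\langle\nabla f,\nabla a\rangle=|H|^2+\Ricci(\nabla f,\nabla f).
\]
As $\nabla G=-G\nabla f/(2f)$, this is equivalent to
\begin{equation}\label{colding}
\Delta(aG)=2b^{-3}\big(|H|^2+\Ricci(\nabla f,\nabla f)\big).
\end{equation}
Let $\psi=(1-\zeta(d/\de))\,\zeta(d-6)$ for small $\de>0$. By (a),
$\int(d^{-1}|\nabla\psi|^2+d^{-2}|\nabla\psi|)\leq C$. Hence
\[
\int\psi^2\Delta(aG)\leq C\int\psi|\nabla\psi|\,d^{-2}(|H|+1)
\leq\int\psi^2b^{-3}|H|^2+C.
\]
Insert \eqref{colding}, use
$\Ricci(\nabla f,\nabla f)\geq|\Ricci(\nabla f,\nabla f)|-Cd^2$, and let
$\de\to0$. This proves Claim (ii).

\smallskip
For $j\geq0$ let $s_j=7\cdot2^{-j}$ and $B^j=B_{s_j}(p)$. Let $a_j$ be the
mean of $a$ on $B^j$, and $\gamma_j=s_j^{-3}\int_{B^j}|a-a_j|^2$.

\smallskip\noindent{\bf Claim (iii).} $\sum_j\gamma_j\leq C$,
$\ |a_j-a_{j+1}|^2\leq C\gamma_j$, and $1/C\leq a_j\leq C$.

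The function $a$ is bounded, smooth away from one point, and has square
integrable gradient, so it lies in $W^{1,2}(B^0)$. The Poincar\'e inequality
gives $\gamma_j\leq Cs_j^{-1}\int_{B^j}d^{-2}|H|^2$, and we sum using Claim
(ii). The second assertion follows from (a). By Claim (i) and (a), $B^j$
contains two sets of volume at least $s_j^3/C$ such that $b\geq s_j/C_1$ on
one and $b\leq s_j/(2C_1)$ on the other, with $C_1=C_1(c_0)$. The Poincar\'e
inequality for $b$ now gives $a_j\geq1/C$, and Claim (iii) is proved.

\smallskip
Choose a smooth function $\theta$ on $(0,\infty)$ with $\theta=1/a_0$ on
$[s_0,\infty)$, $\theta(s_j)=1/a_j$, and
\[
|\theta(s)-1/a_j|+s|\theta'(s)|+s^2|\theta''(s)|\leq C|a_j-a_{j+1}|
\quad\text{on }[s_{j+1},s_j].
\]
Put $u=\theta(b)f$. Then $\nabla u=(\theta+\frac12b\theta')\nabla f$ and
\[
\nabla^2u=(\theta+\tfrac12b\theta')(H+ag)
+\tfrac12(3b\theta'+b^2\theta'')\,db\otimes db.
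\]
On $B^j\setminus B^{j+1}$ the function $b$ is comparable to $s_j$, and
therefore
\[
\Theta_p\leq C\Big(|H|^2+|\Ricci(\nabla f,\nabla f)|+|a-a_j|^2
+\sum_{|i-j|\leq C}\gamma_i\Big).
\]
Claims (ii) and (iii) give the integral bound.

It remains to make $u$ smooth at $p$. Take $\de>0$ so small that
$(B_{4\de}(p),\de^{-2}g)$ is smoothly close to a euclidean ball. By elliptic
estimates for $G$, we have $|\nabla^2u|\leq C$ on $\{\de\leq d\leq2\de\}$,
where $C$ still depends only on $c_0$. Replace $u$ by
$\frac12\zeta(d/\de)d^2+(1-\zeta(d/\de))u$. The annulus contributes at most
$C$ to the integral, and the contribution of $B_\de(p)$ tends to zero as
$\de\to0$.
\end{proof}

For $p\in\Omega_2$ and $0<r\leq1$ we define
\[
\ep_p(r)^2:=r^2+\int_{B_3(p)}\Theta_p\,W_r(d_0(p,\cdot)),\qquad
\bar\ep_p(r):=\frac1r\int_0^r\ep_p(s)\,ds.
\]
The number $\ep_p(r)>0$ changes by a bounded factor when $r$ does. Moreover
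$W_r(s)\leq s^{-3}$ and $\int_0^\infty W_r(s)\frac{dr}r\leq Cs^{-3}$.
Proposition \ref{static}, Jensen's inequality and Fubini's theorem thus give
\begin{equation}\label{summable}
\ep_p\leq C\bar\ep_p,\qquad\bar\ep_p\leq C,\qquad
\int_0^1\bar\ep_p(r)^2\frac{dr}r\leq\int_0^1\ep_p(r)^2\frac{dr}r\leq C.
\end{equation}

\section{Local estimates at positive times}

For $p\in\Omega_2$ fix a smooth domain $\mathcal D_p$ with
${}^0B_6(p)\subset\mathcal D_p\Subset{}^0B_7(p)$. Multiply the function of
Proposition \ref{static} by a function in $C_c^\infty(\mathcal D_p,[0,1])$
which is $1$ on ${}^0B_5(p)$. Let $u_p$ be the solution of $\Box u_p=0$ on
$\mathcal D_p\times[0,T]$ with these initial values and zero boundary values.
It is smooth up to $t=0$, and $|u_p|\leq C$. Put
\[
\E_p:=\nabla^2u_p-g-2t\Ricci.
\]
The standard formulae $\Box\nabla u_p=0$,
$\Box\nabla^2u_p=2\mathring R\nabla^2u_p$ and
$\Box\Ricci=2\mathring R\Ricci$, together with $\mathring Rg=\Ricci$, show
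that
\[
\Box\E_p=2\mathring R\,\E_p.
\]
This tensor measures the failure of the expanding soliton equation. It was
used to study flows coming out of cones in \cite{DSS} and \cite{CLP}.

\begin{theorem}\label{estimates}
Let $A\geq1$. Suppose that $p,p'\in\Omega_2$ and $x$ have pairwise
$d_0$-distances at most $A\sqrt t$, where $t\in(0,T]$. Put
$V=\nabla(u_p-u_{p'})$. Then at $(x,t)$, for all $m\geq0$,
\begin{align}
t^{m/2}|\nabla^m\E_p|&\leq C_m\,\ep_p(\sqrt t),\label{est1}\\
|\nabla u_p|&\leq C\big(\sqrt t\,\bar\ep_p(\sqrt t)+d_t(x,p)\big),
\label{est2}\\
t^{m/2}\big|\nabla^m\big(\Ricci(V,V)\big)\big|&\leq
C_m\big(\ep_p(\sqrt t)^2+\ep_{p'}(\sqrt t)^2\big).\label{est3}
\end{align}
In this theorem and its proof, the constants and $T_0$ may also depend on $A$.
\end{theorem}

\begin{remark}
The important point is that \eqref{est3} is quadratic. From \eqref{est1} and
the Ricci identity one would only get a linear bound, which need not be
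integrable with respect to $dt/t$.
\end{remark}

The following identities are special to dimension three. They allow us to
work without a lower bound on the sectional curvature. For a related estimate
for the equation $\Box h=2\mathring Rh$ see \cite{AC}.

\begin{lemma}\label{algebra}
For every symmetric two-tensor $h$ and every vector $V$,
\begin{itemize}
\item[(i)] $2\langle\mathring Rh,h\rangle\leq\bSc|h|^2$,
\item[(ii)] $2(\mathring R\Ricci)(V,V)=\Sc\Ricci(V,V)
+|\Riem(V,\cdot,\cdot,\cdot)|^2-2|\Ricci(V)|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Diagonalise $h$, with eigenvalues $h_i$. For $\{i,j,l\}=\{1,2,3\}$ we have
$2R_{ijij}=R_{ii}+R_{jj}-R_{ll}$, where $R_{ii}\geq-1$ are the diagonal
entries of $\Ricci$. Hence
\[
\Sc|h|^2-2\langle\mathring Rh,h\rangle
=\sum_{i<j}2R_{ijij}(|h|^2-2h_ih_j)
=\sum_lR_{ll}(\tr h-2h_l)^2\geq-4|h|^2.
\]
Both sides of (ii) are quadratic forms in $V$ which are diagonal in an
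eigenbasis $e_1,e_2,e_3$ of $\Ricci$. So let $V=e_1$, and write $a=R_{1212}$,
$b=R_{1313}$, $c=R_{2323}$. The left side is $2a(a+c)+2b(b+c)$. The right side
is $2(a+b+c)(a+b)+2(a^2+b^2)-2(a+b)^2$. These are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimates}]
\mbox{}

\noindent{\bf Claim (i).} $|\nabla u_p|\leq C$ on ${}^0B_3(p)\times[0,T]$, and
$\int_0^T\int_{{}^0B_3(p)}|\E_p|^2\leq C$.

Let $\psi=\zeta(\ti d_p-3)$. It equals $1$ on ${}^0B_3(p)$ and vanishes
outside ${}^0B_5(p)$. Lemma \ref{dist} gives $\Box\psi\leq C$ and
$|\nabla\psi|\leq C$. We have $\Box|\nabla u_p|^2=-2|\nabla^2u_p|^2$ and
$\Box u_p^2=-2|\nabla u_p|^2$. So for $C_1=C_1(c_0)$ large, the function
$Q=\psi^2|\nabla u_p|^2+C_1u_p^2$ satisfies
\[
\Box Q\leq-\psi^2|\nabla^2u_p|^2.
\]
It is at most $C$ at time zero, and $Q$ and $\nabla Q$ vanish on
$\partial\mathcal D_p$. The maximum principle gives $Q\leq C$. Integrating
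over $\mathcal D_p$ and using $\Sc\geq-3$, we get
$\iint\psi^2|\nabla^2u_p|^2\leq C$. Since $|g+2t\Ricci|\leq C$, the claim
follows.

\smallskip\noindent{\bf Claim (ii).} There is a smooth solution of
$\Box w=\bSc w$ on ${}^0B_3(p)\times[0,T]$ with $1\leq w\leq C$.

This function takes the place of the expressions of type $1+t\Sc$ in
\cite{Si2}. (On a surface, $1+t\Sc$ solves $\Box w=\Sc w$.) Solve the equation
on $\mathcal D_p$ with zero boundary values, and with initial values in
$C_c^\infty(\mathcal D_p,[0,5])$ equal to $5$ on ${}^0B_5(p)$. Then $w\geq0$
and $\Box(w+\ti d_p)\geq0$, so $w\geq5-\ti d_p$ by the maximum principle. This
gives the lower bound. Next,
$\frac d{dt}\int_{\mathcal D_p}w\leq4\int_{\mathcal D_p}w$, so
$\int_{\mathcal D_p}w\leq C$. For $y\in{}^0B_3(p)$ and $r^2\leq T$,
Proposition \ref{L1} and \eqref{moments} now give
$\sup_{[0,r^2]}\int w\,\omega_{y,r}\leq C$. As $\omega_{y,r}\geq r^{-3}/C$ on
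$\mathcal P(y,r^2)$, \eqref{interior} shows that $w(y,r^2)\leq C$. This proves
Claim (ii).

\smallskip
From now on $r=\sqrt t$, where $t$ is the time in the statement, and
$\omega=\omega_{p,r}$. Double integrals are over ${}^0B_2(p)\times[0,r^2]$.
Note that $\omega\geq r^{-3}/C$ on $\mathcal P(x,t)$.

\smallskip\noindent{\bf Claim (iii).} If $h$ is a bounded smooth symmetric
solution of $\Box h=2\mathring Rh$ on ${}^0B_2(p)\times[0,r^2]$, then
\[
\sup_{[0,r^2]}\int|h|^2\omega+\iint\big(|\nabla h|^2+\bSc|h|^2\big)\omega
\leq C\int|h|^2\omega\,\Big|_{t=0}+Cr^4\iint|h|^2.
\]

Put $z=h/w$ and $\ell=\log w$. Then
$\Box z=2\mathring Rz-\bSc z+2\nabla_{\nabla\ell}z$, and Lemma
\ref{algebra}(i) gives
\[
\Box|z|^2\leq-2|\nabla z|^2+2\langle\nabla\ell,\nabla|z|^2\rangle.
\]
Using $\Box w=\bSc w$ and $\Box w^{-1}=-(\bSc+2|\nabla\ell|^2)w^{-1}$, we find
\begin{align*}
(\Box-\bSc)(w|z|^2)&\leq-2w|\nabla z|^2,\\
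(\Box-\bSc)(w^{-1}|z|^2)&\leq w^{-1}\big(-2(\bSc+|\nabla\ell|^2)|z|^2
-2|\nabla z|^2+8|\nabla\ell||z||\nabla z|\big)\\
&\leq w^{-1}\big(-(2\bSc+|\nabla\ell|^2)|z|^2+14|\nabla z|^2\big).
\end{align*}
Let $Q=(8w+w^{-1})|z|^2$. By Claim (ii), $Q$ is comparable to $|h|^2$, and
$|\nabla h|^2\leq C(|\nabla z|^2+|\nabla\ell|^2|z|^2)$. Therefore
\[
(\Box-\bSc)Q+C^{-1}\big(|\nabla h|^2+\bSc|h|^2\big)\leq0,
\]
and Claim (iii) follows from Proposition \ref{L1}.

\smallskip\noindent{\bf Claim (iv).} The estimates \eqref{est1} and
\eqref{est2} hold.

Claims (i) and (iii) give
$\sup_{[0,r^2]}\int|\E_p|^2\omega\leq C\ep_p(r)^2$. So \eqref{est1} follows
from \eqref{interior} and the Cauchy--Schwarz inequality. As $A$ was
arbitrary, we may use \eqref{est1} below with a larger value of $A$.

The Bochner and contracted Bianchi identities give
\[
\Div\E_p=\Delta\nabla u_p-t\nabla\Sc,\qquad
\nabla\tr\E_p=\Delta\nabla u_p-\Ricci(\nabla u_p)-2t\nabla\Sc.
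\]
Hence
\[
D_t\nabla u_p=\Delta\nabla u_p=-\Ricci(\nabla u_p)+2\Div\E_p-\nabla\tr\E_p.
\]
We integrate this at the fixed point $p$. Since $\nabla u_p(p,0)=0$ and
$\Ricci\geq-1$, \eqref{est1} yields
\[
|\nabla u_p|(p,t)\leq C\int_0^t\ep_p(\sqrt s)\frac{ds}{\sqrt s}
\leq Cr\,\bar\ep_p(r).
\]
By \eqref{est1} and (b), $|\nabla^2u_p|\leq C$ along a minimising
$g(t)$-geodesic from $p$ to $x$. This proves \eqref{est2}.

\smallskip\noindent{\bf Claim (v).} The estimate \eqref{est3} holds.

Write $\ep^2=\ep_p(r)^2+\ep_{p'}(r)^2$ and
\[
k=\nabla V=\E_p-\E_{p'},\quad S=\Riem(V,\cdot,\cdot,\cdot),\quad
P=\Ricci(V),\quad\varphi=\Ricci(V,V).
\]
By the Ricci identity, $S$ is, up to sign and the order of its arguments, the
tensor $\nabla_ik_{jl}-\nabla_jk_{il}$, and $P=\Div k-\nabla\tr k$. In
particular
\begin{equation}\label{SP}
|\nabla^mS|+|\nabla^mP|\leq C_m|\nabla^{m+1}k|.
\end{equation}
We have ${}^0B_2(p)\subset{}^0B_3(p')$, and
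$\omega\leq CW_r(d_0(p',\cdot))$ at time zero. So Claims (i) and (iii) give
\begin{equation}\label{kenergy}
\iint|k|^2\leq C,\qquad\sup_{[0,r^2]}\int|k|^2\omega
+\iint\big(|\nabla k|^2+\bSc|k|^2\big)\omega\leq C\ep^2.
\end{equation}
Since $\Box V=0$,
\[
\Box\varphi=2(\mathring R\Ricci)(V,V)-4(\nabla_aR_{ij})k_{ai}V_j
-2R_{ij}k_{ai}k_{aj}.
\]
Substituting $(\nabla_aR_{ij})V_j=\nabla_aP_i-R_{ij}k_{aj}$ and using Lemma
\ref{algebra}(ii), we obtain
\begin{equation}\label{phi}
(\Box-\Sc)\varphi=F:=|S|^2-2|P|^2-4\langle k,\nabla P\rangle
+2R_{ij}k_{ai}k_{aj}.
\end{equation}
Each term of $F$ is quadratic in $k$ and its derivatives.

Let $Q=\varphi+4|V|^2$. As $\varphi\geq-|V|^2$ and $\bSc\geq1$, we have
$|\varphi|\leq Q$ and
\[
(\Box-\bSc)Q=F-8|k|^2-4\varphi-4\bSc|V|^2\leq F
\leq C\big(|\nabla k|^2+\bSc|k|^2\big)+\Div Z,
\]
where $Z=-4k(P)$. The last step uses \eqref{SP} and \eqref{scal}. We now
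bound the terms which appear in Proposition \ref{L1}. By \eqref{omega},
\eqref{SP} and \eqref{kenergy},
\[
\iint|Z||\nabla\omega|\leq
C\iint\big(|\nabla k|^2\omega+|k|^2(r^{-2}\omega+r^4)\big)\leq C\ep^2.
\]
By Claim (i) and \eqref{scal}, $\iint Q\leq C\iint\bSc\leq C$. The form
$\Ricci+4g$ is positive, so at time zero
\[
Q\leq2\Theta_p+2\Theta_{p'}+Cd_0(p,\cdot)^2+Cd_0(p',\cdot)^2,
\]
and \eqref{moments} gives $\int Q\omega|_{t=0}\leq C\ep^2$. Proposition
\ref{L1} and \eqref{kenergy} thus imply
\[
\sup_{[0,r^2]}\int|\varphi|\,\omega\leq C\ep^2.
\]
Finally, \eqref{est1}, \eqref{SP} and (c) show that
$t^{1+i/2}|\nabla^iF|\leq C_i\ep^2$ on $\mathcal P(x,t)$. Applying
\eqref{interior} to \eqref{phi} proves Claim (v), and with it the theorem.
\end{proof}

\section{A local bi-Lipschitz estimate for the flow}\label{secflow}

We first construct the vector field, and then follow its integral curves.

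\begin{proposition}\label{field}
There is a smooth time dependent vector field $Y$ on $\Omega_1\times(0,T]$
with the following property. If $x,p\in\Omega_1$, $d_t(x,p)\leq\sqrt t$ and
\[
\ka:=\bar\ep_p(\sqrt t)+\frac{d_t(x,p)}{\sqrt t},
\]
then at $(x,t)$
\[
\sqrt t\,|Y|\leq C\ka,\qquad t|\nabla Y|\leq C,\qquad
t\,|\Lie_Yg-2\Ricci|\leq C\ka^2.
\]
\end{proposition}

\begin{proof}
By (b) and \eqref{partition} there is an $A_0=A_0(c_0)$ such that
$p\in{}^0B_{A_0r_\al}(x_\al)$ whenever $(x,t)$ is in the support of $\chi_\al$
and $d_t(x,p)\leq\sqrt t$. We consider only those $\al$ for which this support
meets $\Omega_1\times(0,T]$. For them
${}^0B_{A_0r_\al}(x_\al)\subset\Omega_2$. Choose $p_\al$ in this ball such
that $\ep_{p_\al}(r_\al)$ is at most twice the infimum of
$y\mapsto\ep_y(r_\al)$ over the ball. This is possible because the infimum is
at least $r_\al$.

Let $\Lambda={\rm Id}+2t\Ricci\geq\frac12$, regarded as an endomorphism of
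$TM$. Let $\Gamma$ be the symmetric vector valued bilinear form with
$\Gamma(v,v)=\Lambda^{-1}(\nabla_v\Lambda)v$. Define
\begin{gather*}
U=\sum_\al\chi_\al\nabla u_{p_\al},\qquad\eta=\Lambda^{-1}U,\qquad
\xi=\eta+\tfrac12\Gamma(\eta,\eta),\\
Y=2\Ricci(\xi)-\tfrac12\nabla\big(\Ricci(\xi,\xi)\big).
\end{gather*}

Now fix $x,p,t$ as in the statement, and keep only the at most $C$ indices
$\al$ for which $(x,t)$ lies in the support of $\chi_\al$. By the choice of
$p_\al$ and \eqref{summable},
\[
\ep_{p_\al}(\sqrt t)\leq C\ep_p(\sqrt t)\leq C\ka,\qquad\ka\leq C.
\]
Theorem \ref{estimates} applies to $x$ and any two of the points $p,p_\al$,
with $A=4A_0$. The definitions above and the asserted estimates are invariant
under parabolic scaling (with $u_p$ scaled like the metric), so we take $t=1$.
All estimates below are at the point $x$. By Theorem \ref{estimates} and (c),
the fields $U,\eta,\xi$ and their derivatives are bounded. In particular
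$|\nabla Y|\leq C$.

Put $V_\al=\nabla(u_{p_\al}-u_p)$. If $V$ is one of the fields $V_\al$ or
$V_\al-V_\beta$, then
\begin{equation}\label{V}
|V|\leq C,\qquad|\nabla^{m+1}V|\leq C_m\ka,\qquad
|\nabla^m(\Ricci(V,V))|\leq C_m\ka^2.
\end{equation}
Call $v\in T_xM$ \emph{negligible} if $v=\sum_\al c_\al V_\al(x)+v'$ with
$|c_\al|\leq C$ and $|v'|\leq C\ka$. As usual, $C$ may increase finitely many
times. A negligible vector need not be short. We write $v_1\equiv v_2$ if
$v_1-v_2$ is negligible.

\smallskip\noindent{\bf Claim (i).} If $v,v_1,v_2$ are negligible and
$0\leq m\leq2$, then
\begin{gather}
|(\nabla^m\Ricci)(v,\cdot)|+|(\nabla^m\Gamma)(v,\cdot)|\leq C\ka,\label{N1}\\
|(\nabla^m\Ricci)(v_1,v_2)|\leq C\ka^2.\label{N2}
\end{gather}
Moreover $\Lambda v$ and $\Lambda^{-1}v$ are negligible.

Let $V$ be as in \eqref{V}. By \eqref{SP}, \eqref{V} and the product rule,
\[
|(\nabla^m\Riem)(V,\cdot,\cdot,\cdot)|\leq C_m\ka\quad\text{for all }m.
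\]
Taking a trace gives the same bound for $(\nabla^m\Ricci)(V,\cdot)$. By the
second Bianchi identity, it also holds when $V$ is put into the innermost
derivative slot of $\nabla^{m+1}\Ricci$. These two facts imply \eqref{N1}.
Next expand $\nabla^m(\Ricci(V,V))$ by the product rule. Each term other than
$(\nabla^m\Ricci)(V,V)$ contains either two differentiated factors $V$, or one
such factor together with some $(\nabla^i\Ricci)(V,\cdot)$. Hence
$|(\nabla^m\Ricci)(V,V)|\leq C\ka^2$. Using this for $V_\al$, $V_\beta$ and
$V_\al-V_\beta$, we get $|(\nabla^m\Ricci)(V_\al,V_\beta)|\leq C\ka^2$.
Together with \eqref{N1} this gives \eqref{N2}. Finally,
$\Lambda v-v=2\Ricci(v)$ and $\Lambda^{-1}v-v=-2\Lambda^{-1}\Ricci(v)$ have
length at most $C\ka$. This proves Claim (i).

\smallskip
Take any unit speed geodesic through $x$. Let $\tau$ be its tangent field, and
let a prime denote covariant differentiation along it.

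\smallskip\noindent{\bf Claim (ii).} $\xi\equiv0$, $\ \xi'\equiv\tau$ and
$\xi''\equiv0$.

Near $x$ we have $U=\nabla u_p+\sum_\al\chi_\al V_\al$ and
$\nabla^2u_p=\Lambda+\E_p$. So \eqref{est1}, \eqref{est2}, \eqref{partition}
and \eqref{V} give
\[
U\equiv0,\qquad U'\equiv\Lambda\tau,\qquad U''\equiv\Lambda'\tau.
\]
On the other hand,
\[
U=\Lambda\eta,\qquad U'=\Lambda'\eta+\Lambda\eta',\qquad
U''=\Lambda''\eta+2\Lambda'\eta'+\Lambda\eta''.
\]
Using Claim (i) we find in turn that
\[
\eta\equiv0,\qquad\eta'\equiv\tau,\qquad
\eta''\equiv-\Lambda^{-1}\Lambda'\tau=-\Gamma(\tau,\tau).
\]
In $\Gamma(\eta,\eta)$ and its first two derivatives, every term containing an
undifferentiated $\eta$ has length at most $C\ka$, by \eqref{N1}. Therefore
$\xi\equiv\eta$, $\xi'\equiv\eta'$ and
\[
\xi''\equiv\eta''+\Gamma(\eta',\eta')\equiv\eta''+\Gamma(\tau,\tau)\equiv0,
\]
which proves Claim (ii).

\smallskip
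Along the geodesic,
\[
\langle Y,\tau\rangle=2\Ricci(\xi,\tau)-\tfrac12\Ricci'(\xi,\xi)
-\Ricci(\xi,\xi').
\]
So $|Y|\leq C\ka$ by \eqref{N1}. Differentiating once more and writing
$\nu=\xi'-\tau$, we obtain the exact identity
\begin{align*}
\langle Y',\tau\rangle-\Ricci(\tau,\tau)={}&-\Ricci(\nu,\nu)
-2\Ricci'(\xi,\nu)\\
&-\Ricci(\xi,\xi'')-\tfrac12\Ricci''(\xi,\xi).
\end{align*}
The vectors $\xi,\nu,\xi''$ are negligible, so by \eqref{N2} the right side
has absolute value at most $C\ka^2$. The left side is
$\frac12(\Lie_Yg-2\Ricci)(\tau,\tau)$, and $\tau$ is an arbitrary unit vector
at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
The integral bound \eqref{summable} refers to a fixed point $p$, so we must
keep each integral curve close to its starting point. To do so we switch $Y$
off where it is not small. Put
\[
\ti Y=\psi Y,\qquad\psi=\zeta\big(t|Y|^2/\si^2\big),
\]
where $\si=\si(c_0)\in(0,\frac1{10})$ is chosen in Claim (ii). Then $\ti Y$ is
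smooth and $|\ti Y|\leq2\si/\sqrt t$. As $\Omega\Subset M$, there is an
$s\in(0,T)$ with $\frac12g(0)\leq g(s)\leq2g(0)$ on $\Omega$. None of the
constants below depends on $s$.

For $p\in\Omega$ let $x(t)=\Phi_t(p)$ be the integral curve of $\ti Y$ with
$x(s)=p$. Put
\[
l(t)=d_t(p,x(t)),\qquad\de(t)=l(t)/\sqrt t,\qquad
\bar\ep(t)=\bar\ep_p(\sqrt t).
\]
The function $l$ is locally Lipschitz, and the differential inequalities below
hold almost everywhere.

\smallskip\noindent{\bf Claim (i).} The curve exists on $[s,T]$, and
$\de\leq8\si$.

As long as it exists and $l\leq1$, the bound $\Ricci\geq-1$ gives
$\frac{dl}{dt}\leq l+2\si/\sqrt t$. So $l\leq8\si\sqrt t$. By (b), the curve
stays in $\Omega_{1/2}\Subset\Omega_1$, and the claim follows.

\smallskip\noindent{\bf Claim (ii).} If $\si$ is small enough, then
$\int_s^T\de^2\frac{dt}t\leq C$.

Suppose $l(t)>0$, and let $\gamma$ be a unit speed minimising $g(t)$-geodesic
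from $p$ to $x(t)$. It lies in $\Omega_1$. With $\psi=\psi(x(t),t)\in[0,1]$,
the first variation formula gives
\begin{align*}
\frac{dl}{dt}&\leq-\int_\gamma\Ricci(\dot\gamma,\dot\gamma)
+\psi\,\langle Y,\dot\gamma\rangle|_{x(t)}\\
&=-(1-\psi)\int_\gamma\Ricci(\dot\gamma,\dot\gamma)
+\psi\,\langle Y,\dot\gamma\rangle|_p
+\frac\psi2\int_\gamma(\Lie_Yg-2\Ricci)(\dot\gamma,\dot\gamma)\\
&\leq l+\frac{C\bar\ep}{\sqrt t}+\frac Ct(\bar\ep+\de)^2\,l.
\end{align*}
The last line uses Proposition \ref{field} at each point of $\gamma$. The
resulting inequality also holds when $l(t)=0$, because then
$\frac{dl}{dt}\leq|Y|(p,t)$. Since $\bar\ep\leq C$ and $\de\leq1$, we get
\[
t\frac{d\de}{dt}\leq\big(T+C_2\de^2-\tfrac12\big)\de+C_2\bar\ep,
\]
where $C_2=C_2(c_0)$ does not depend on $\si$. Fix $\si$ such that
$64C_2\si^2\leq\frac18$, and recall that $T\leq\frac18$. Then
$t\frac{d\de}{dt}\leq-\frac14\de+C_2\bar\ep$, and so
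\[
t\frac d{dt}\de^2\leq-\tfrac14\de^2+4C_2^2\bar\ep^2.
\]
Integrate with respect to $dt/t$, using $\de(s)=0$ and \eqref{summable}. This
proves Claim (ii).

\smallskip\noindent{\bf Claim (iii).}
$t|\Lie_{\ti Y}g-2\Ricci|\leq C(\bar\ep+\de)^2$ at $(x(t),t)$.

If $\sqrt t|Y|<\si$ at this point, then $\ti Y=Y$ nearby, and Proposition
\ref{field} applies. Otherwise the same proposition shows that
$\bar\ep+\de\geq\si/C$, while $t|\nabla\ti Y|+t|\Ricci|\leq C$. The claim
holds in both cases.

\smallskip
By Claim (i), the maps $\Phi_t:\Omega\to M$, $t\in[s,T]$, are smooth
embeddings. They satisfy
\[
\frac d{dt}\Phi_t^*g(t)=\Phi_t^*\big(\Lie_{\ti Y}g-2\Ricci\big).
\]
Claims (ii) and (iii) and \eqref{summable} show that, for
$0\neq v\in T_pM$,
\[
\left|\log\frac{|d\Phi_T(v)|_{g(T)}}{|v|_{g(s)}}\right|
\leq C\int_s^T(\bar\ep+\de)^2\frac{dt}t\leq C.
\]
So $\Phi=\Phi_T$ has both of the required properties. They are unaffected by
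the rescaling made in Section \ref{seccut}.
\end{proof}

\section{Results for manifolds and their limits}

We use the following existence theorems of Simon and Topping (Theorems 1.1 and
1.7 of \cite{ST2}). Suppose that $B_1(x_0)\Subset(M^3,g)$, that
$\Ricci\geq-1$ on this ball, and that its volume is at least $v_0$. Then there
is a Ricci flow on $B_{19/20}(x_0)\times[0,T_1]$ starting at $g$, with
$\Ricci\geq-c$ and $|\Riem|\leq c/t$, where $T_1>0$ and $c$ depend only on
$v_0$. If $M$ is complete and the hypotheses hold for every unit ball, then
such a flow exists on all of $M$.

\begin{proof}[Proof of Theorem \ref{local}]
Scale so that $r=1$, take the local flow just described, and let
$\Omega=B_{1/4}(x_0)$. For $x\in\Omega$, the ball $B_{1/2}(x)$ is relatively
compact in the domain of the flow. It contains $\Omega$, whose volume is
bounded from below by Bishop--Gromov comparison. So Theorem \ref{flow} applies
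after distances are doubled, and gives $\Phi$ for some $T=T(v_0)>0$.

By (b) and (c), normal coordinates of $g(T)$ centred at $\Phi(x_0)$ exist on a
ball whose radius depends only on $v_0$, and change lengths there by at most a
factor of two. Composing them with $\Phi$, we obtain
$\rho=\rho(v_0)\in(0,\frac14)$, $L=L(v_0)\geq1$ and a smooth embedding
$\Psi:B_\rho(x_0)\to\R^3$ with
\[
\Psi(x_0)=0,\qquad|v|/L\leq|d\Psi(v)|\leq L|v|.
\]
Lifting radial segments shows that, for $s\leq\rho$, the set $\Psi(B_s(x_0))$
contains the ball of radius $s/L$ about $0$. Let $\de_0=\rho/(2L^2)$ and
$x,y\in B_{\de_0}(x_0)$. A minimising geodesic from $x$ to $y$ lies in
$B_\rho(x_0)$, and the segment from $\Psi(x)$ to $\Psi(y)$ lies in
$\Psi(B_\rho(x_0))$. This gives the two distance inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $x\in X$, and choose $x_i\in M_i$ converging to $x$. By Bishop--Gromov
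comparison, $\vol(B_1(x_i))$ has a positive lower bound. Let $\Psi_i$ be the
charts at $x_i$ from Theorem \ref{local}, with $r=1$, and let
$\mathbb B\subset\R^3$ be the open ball of radius $\de_0/L$ about $0$. By the
Arzel\`a--Ascoli theorem, a subsequence of the maps
$\Psi_i^{-1}:\mathbb B\to M_i$ converges to an $L$-bi-Lipschitz map
$F:\mathbb B\to X$. Suppose that $d(x,z)<\de_0/L^2$ and $z_i\to z$. For large
$i$ the points $\Psi_i(z_i)$ lie in a fixed compact subset of $\mathbb B$, so
$z\in F(\mathbb B)$. Hence $F^{-1}$ is a bi-Lipschitz homeomorphism from
$B_{\de_0/L^2}(x)$ onto an open subset of $\mathbb B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
(i) Apply Theorem \ref{local} with $r=i$, for $i\to\infty$. The inverses of
the charts subconverge to an $L$-bi-Lipschitz map $\R^3\to M$. It is onto, by
the argument in the preceding proof.

(ii) First let $(M,g)$ be one of the manifolds used to define
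$\mathcal M(v_0,D)$. Apply Theorem \ref{flow} to the global flow, with
$\Omega=M$ and a fixed $T=T(v_0)$. As $M$ is closed and connected, $\Phi$ is a
diffeomorphism. It is $L_1$-bi-Lipschitz from $(M,g)$ to $(M,g(T))$, with
$L_1=L_1(v_0)$. By (c) and the diameter bound, the manifolds $(M,g(T))$ lie in
a class $\mathcal N$ which is compact in the smooth Cheeger--Gromov topology.

We use the following observation twice. Suppose that $X_i\to X$ in
$\mathcal M(v_0,D)$, and that $\Phi_i:X_i\to N_i\in\mathcal N$ are
$L_1$-bi-Lipschitz homeomorphisms. After passing to a subsequence, there are
diffeomorphisms $\psi_i:N_i\to N\in\mathcal N$ whose bi-Lipschitz constants
tend to $1$. By the Arzel\`a--Ascoli theorem, we may also assume that
$\psi_i\circ\Phi_i$ converges uniformly to an $L_1$-bi-Lipschitz homeomorphism
$\Phi_\infty:X\to N$. Taking the $X_i$ to be manifolds as above proves (ii),
with a target in $\mathcal N$.

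(iii) By (ii), the observation applies to every convergent sequence
$X_i\to X$ in $\mathcal M(v_0,D)$. Along the subsequence, the homeomorphisms
\[
f_i=\Phi_\infty^{-1}\circ\psi_i\circ\Phi_i:X_i\to X
\]
are eventually $2L_1^2$-bi-Lipschitz, and
$\sup_{x,y}|d(f_i(x),f_i(y))-d(x,y)|\to0$.

Suppose that (iii) fails for $L=4L_1^4$ and some $D$ and $\eta$. Then there
are counterexamples $X_i,X_i'$ with $d_{GH}(X_i,X_i')\to0$. By Gromov's
compactness theorem we may assume that both sequences converge to the same
space $X$. Construct $f_i$ and $f_i'$ along a common subsequence. For large
$i$, the map $(f_i')^{-1}\circ f_i$ has the properties required in (iii),
which is a contradiction.
\end{proof}

\begin{remark}
The dependence of $L$ on $v_0$ in Theorem \ref{global}(i) cannot be removed.
A manifold which is $L$-bi-Lipschitz homeomorphic to $\R^3$ satisfies
$\vol(B_r(x))\geq\frac{4\pi}3L^{-6}r^3$, whereas smoothings of narrow round
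cones have $\Ricci\geq0$ and arbitrarily small positive asymptotic volume
ratio.
\end{remark}

\end{document}
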